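\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\step}[1]{\par\smallskip\noindent$\blacktriangleright$ \textit{#1 :}}

\title{Non-surjectivity of the exponential map for two-dimensional ideal fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-point problem for the Euler equations on a compact surface: given an area-preserving diffeomorphism isotopic to the identity, find an ideal flow which realizes it at a given time. We show that this problem may have no solution. On a disc with two or more holes, we construct a smooth metric and a smooth diffeomorphism which is reached by no classical solution, whatever its energy. This answers the surjectivity problem of Khesin, Misio{\l}ek and Shnirelman in the negative. In a Euclidean domain, we obtain the same conclusion in a prescribed homotopy class, for data of any finite smoothness. The proof confines every candidate to one stable vortex, whose flow is regular at the final time but not at intermediate times.
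\end{abstract}

\tableofcontents

\section{Introduction}
This introduction first recalls the two-point problem of ideal hydrodynamics and what is known about it. It then defines the singular vortices on which the paper rests, and ends with our two theorems.

\subsection{The model and associated literature}
Let $(M,g)$ be a compact oriented Riemannian surface, with area measure $\mu$ and outer unit normal $\nu$ along its boundary. The Euler equations are
\begin{equation}\label{euler}
\partial_tu+\nabla_uu=-\nabla P,\qquad \operatorname{div}u=0,\qquad g(u,\nu)|_{\partial M}=0.
\end{equation}
A solution is called \textit{classical} if $u$ is $C^1$ on $[0,T]\times M$ and $P,\nabla P$ are continuous. Its flow, defined by
$$\partial_tX(t,a)=u\big(t,X(t,a)\big),\qquad X(0,a)=a,$$
consists of area-preserving $C^1$ diffeomorphisms. By Arnold \cite{A66}, such flows are the geodesics of the $L^2$ metric on the group of area-preserving diffeomorphisms. For $s>2$, Ebin and Marsden \cite{EM70} proved that the exponential map $\exp:u(0,\cdot)\mapsto X(1,\cdot)$ covers a neighborhood of the identity in the $H^s$ completion $\mathscr{D}^s_\mu(M)$ of this group. Two-dimensional solutions exist for all time, so the Hopf--Rinow theorem suggests the following question.
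\begin{center}
\textit{Does $\exp$ map onto the identity component of $\mathscr{D}^s_\mu(M)$?}
\end{center}
This is the \textit{surjectivity problem} of Khesin, Misio{\l}ek and Shnirelman \cite[Problem 8(i)]{KMS23}. For planar domains it is discussed in \cite[Rem. 2.8]{DE23}.

Several results point towards a positive answer. On closed surfaces the exponential map is Fredholm of index zero \cite{EMP06}, see also \cite{S05}. Partial results in the large are due to Misio{\l}ek and Preston \cite{MP10}, and Heslin \cite{H21} showed that geodesics inherit the smoothness of their endpoints. Recently, Drivas, Heslin and Misio{\l}ek \cite{DHM26} gave a criterion of Hopf--Rinow type. In the negative direction, Shnirelman \cite{S85} found three-dimensional configurations that are not joined by a shortest path. A result of this kind concerns minimizers only, and leaves room for geodesics of larger energy. The relaxed theories of Brenier \cite{B89} and Shnirelman \cite{S00} provide minimizers, but these need not be classical flows.

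The same question arises in solar physics. In van Ballegooijen's model \cite{vB85} of a magnetic field tied to two parallel plates, the equilibrium equation is \eqref{euler}, the height playing the role of time. Parker \cite{P72} argued that a regular displacement of the footpoints need not admit a regular equilibrium. We refer to \cite{ZHQB18} for a numerical study.

\subsection{Singular vortices}
By rescaling time, we may take $T=\pi$ throughout. Given $K>0$, we use on the plane the coordinates
$$z=p+iq=re^{i\vartheta},\qquad s\triangleq\log r,\qquad w\triangleq\sqrt{K/2}\;rz,$$
and we put $D\triangleq\partial_\vartheta=p\partial_q-q\partial_p$. The Lebesgue measure in $w$ is $Kr^2dp\,dq$. Products of one-forms are symmetric, and inequalities between symmetric tensors are meant as quadratic forms. We write $O(r^\infty)$ for a function or a tensor which is smooth in $z$ and vanishes to infinite order at $0$.

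\begin{defin}[Singular vortex]\label{def vortex}
A singular vortex is a quadruple $(M,g,Y,u_\star)$ with the following properties.
\begin{enumerate}[label=\textnormal{(V\arabic*)}]
\item $M$ is a smooth convex body of the $w$-plane, deprived of finitely many round holes, with $0$ in its interior. Its smooth structure is the usual one away from $0$. Near $0$ it is defined by a chart $(x,y)$, where $x,y$ are smooth functions of $z$ such that
\begin{equation}\label{chart}
x=q+O(r^5),\qquad y=K\big(q^2p+\tfrac13p^3\big)+O(r^7),\qquad dy\wedge dx=Kr^2dp\wedge dq.
\end{equation}
The metric $g$ is smooth for this structure, and $\mu$ is the Lebesgue measure in $w$.
\item $Y$ is a smooth vector field on $M\setminus\{0\}$ with $\operatorname{div}Y=4$, pointing outward along $\partial M$. It equals $\partial_s=r\partial_r$ on a disc $\mathcal{D}=\{r\leqslant r_0\}$, which is either all of $M$ or disjoint from $\partial M$.
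\item There exist smooth functions $\Omega,\Gamma,S$ of $z$, vanishing on $M\setminus\mathcal{D}$, with $\Omega$ and $\Gamma$ radial, such that
$$u_\star=\Omega D,\qquad \Omega=1+O(r^8),\qquad g(u_\star,\cdot)=\Gamma d\vartheta+dS,\qquad\Gamma(0)=0.$$
\end{enumerate}
\end{defin}
Property (V3) implies that $u_\star$ is a steady solution of \eqref{euler} away from $0$. Its flow
$$X_\star(t,z)\triangleq e^{it\Omega(r)}z$$
consists of area-preserving homeomorphisms of $M$. We stress that the surface and the metric are smooth at $0$. Only the vortex is singular there.

\begin{remark}\label{rem loss}
By \eqref{chart}, the Jacobian matrix of $(x,y)\mapsto(p,q)$ is $r^{-2}$ times a smooth function of $z$. Hence a smooth function of $z$ which is $O(r^{3k+1})$ is of class $C^k$ on $M$, and a tensor which is $O(r^\infty)$ is smooth on $M$.
\end{remark}

Denoting by $L_Y$ the Lie derivative, we set
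\begin{equation}\label{def h}
\cL\triangleq\tfrac16(L_Y+4),\qquad h_t\triangleq\cL\big(X_\star(t)^*g\big),\qquad\gamma\triangleq\cL\Gamma.
\end{equation}
For $b\in\mathbb{R}$ and a $C^1$ path $c:[0,\pi]\to M\setminus\{0\}$ with $c(0)=c(\pi)$, let
\begin{equation}\label{def I}
I_b(c)\triangleq\frac12\int_0^\pi h_t(\dot c,\dot c)\,dt+\oint_c\big(\gamma-\tfrac b4r^4\big)d\vartheta.
\end{equation}

\begin{defin}[Stability]\label{def stable}
A singular vortex is stable if there exist $b\in\mathbb{R}$ and $\varepsilon>0$ such that $I_b(c)\geqslant0$ for every such $c$, with strict inequality when $c$ is nonconstant and starts in $\{r<\varepsilon\}$.
\end{defin}

\subsection{Main results and strategy of proof}
\begin{theo}\label{thm main}
\textbf{$($Non-surjectivity of the exponential map$)$}\\
Let $m\geqslant2$ and let $M$ be a closed disc with $m$ holes. There exist a $C^\infty$ metric $g$ on $M$ and a $C^\infty$ area-preserving diffeomorphism $\varphi$ such that:
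\begin{enumerate}[label=(\roman*)]
\item outside a closed disc contained in the interior of $M$, the metric is Euclidean and $\varphi$ is the identity;
\item $\varphi$ is joined to the identity by a smooth path of area-preserving diffeomorphisms;
\item no classical solution of \eqref{euler} satisfies $X(T,\cdot)=\varphi$ for some $T>0$.
\end{enumerate}
In particular, for every $s>2$, the exponential map is not onto the identity component of $\mathscr{D}^s_\mu(M)$.
\end{theo}

The obstruction is also present without curvature.

\begin{theo}\label{thm flat}
\textbf{$($A Euclidean braid without Euler flow$)$}\\
Let $k\geqslant1$. There exist a compact simply connected domain $M\subset\mathbb{R}^2$ with analytic boundary, an area-preserving $C^k$ diffeomorphism $\varphi$ of $M$, and an isotopy of homeomorphisms from the identity to $\varphi$, which is not homotopic with fixed endpoints to the flow of any classical solution of the Euclidean Euler equations.
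\end{theo}

\begin{remark}
Some comments on these statements are in order.
\begin{enumerate}
\item The excluded solutions are not assumed to be minimizing, steady or symmetric. Nothing is assumed on their energy or on the sign of their vorticity.
\item The holes in Theorem \ref{thm main} serve only to fix the homotopy class of the isotopy.
\item In Parker's problem the homotopy class is part of the data, since it is the topology of the field lines. Theorem \ref{thm flat} thus provides, in the model of \cite{vB85}, footpoint data of class $C^k$ without classical equilibrium.
\item We do not treat closed surfaces, nor Euclidean domains when the homotopy class is left free.
\end{enumerate}
\end{remark}

Our scheme loosely resembles the work of Marin and Roulley \cite{MR25} on vortex caps, see also \cite{DEJ24}. There, the variational stability of a monotone shear confines the solution near a steady flow, and the stretching is then read off by comparing the longitudes of two marked particles. Our proof has two analogous steps, with an endpoint condition in place of the smallness of the data.

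Suppose that $X(\pi,\cdot)=X_\star(\pi,\cdot)$, so that the relative trajectories $c_a(t)\triangleq X_\star(-t,X(t,a))$ are closed. Testing \eqref{euler} against the transported field $Y$, we obtain in Proposition \ref{prop virial}
$$\int_MI_b(c_a)\,d\mu(a)\leqslant0.$$
For a stable vortex the confinement is therefore exact: $X=X_\star$ near the center. Now $X_\star$ takes two particles at distance $p^3$ and separates them by $p$ after a quarter of a turn, which no classical flow can do. Yet after half a turn the same flow is the smooth map $(x,y)\mapsto(-x,-y)$, exactly in Theorem \ref{thm main} and to high order in Theorem \ref{thm flat}.

Stability comes from monotonicity. Near the center, the horizontal velocity increases with $y$, so two particles of the vortex overtake each other once per half-turn. Any competing path must meet each of them at least once, and Lemma \ref{lem overtaking} turns this count into an inequality.

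Three further ideas are borrowed. Deducing uniqueness from a dilation identity and a minimality property is the method of Knops and Stuart \cite{KS84} in elasticity. For the Euler equations, functionals built on transported vector fields appear in \cite{AS26}. Proving minimality particle by particle, up to the time of a half-turn, is due to Brenier \cite{B89}. Finally, the constant $b$ is a multiplier for the Calabi invariant, whose role in the $L^2$ geometry goes back to \cite{ER91}.\\

\noindent\textbf{Plan of the paper :} Section \ref{sec prelim} shows that the endpoint of a stable vortex cannot be reached. Section \ref{sec proof} constructs stable vortices and proves both theorems.

\section{Preliminary properties}\label{sec prelim}
In this section $(M,g,Y,u_\star)$ is an arbitrary singular vortex.

\subsection{Winding and overtaking of particles}
Let $C(t,\cdot)$, $0\leqslant t\leqslant\pi$, be an isotopy of area-preserving homeomorphisms of $M$ which starts and ends at the identity. We write $c_a\triangleq C(\cdot,a)$ and regard these loops as curves in the $w$-plane. For $a\neq a'$, the winding number of $c_a-c_{a'}$ around $0$ is an integer depending continuously on $(a,a')$, hence a constant. We call $C$ \textit{untwisted} if this constant is zero.

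\begin{lem}\label{lem winding}
\begin{enumerate}[label=(\roman*)]
\item If $M$ has at least two holes, then $C$ is untwisted.
\item If $C$ is untwisted, then $c_a$ is contractible in $\partial M$ for every $a\in\partial M$. If moreover almost every $c_a$ is $C^1$ and $\int_M\int_0^\pi|\dot c_a|\,dt\,d\mu<\infty$, then
$$\int_M\oint_{c_a}r^4d\vartheta\;d\mu(a)=0.$$
\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ Take $a$ and $a'$ on the boundaries of two different holes. Their trajectories are separated by a straight line.

$(ii)$ Two distinct points of a boundary component never meet, so they make the same number $j$ of turns along it. The component being a convex curve, their chord also makes $j$ turns. Thus $j=0$. All trajectories are freely homotopic, so they are all contractible in $M$.

We now express the Calabi invariant as a mean winding number, as in \cite{GG97}. The one-form $\lambda\triangleq\int_Md_w\arg(w-w')\,d\mu(w')$ is continuous, and $d\lambda=2\pi\,dw_1\wedge dw_2$ inside $M$. Hence $\lambda-\pi|w|^2d\vartheta$ is closed there. The integral $\int_M|w-w'|^{-1}d\mu(w')$ is bounded and $C(t,\cdot)$ preserves $\mu$, so Fubini's theorem gives
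$$0=\iint_{M\times M}\int_0^\pi\frac{d}{dt}\arg(c_a-c_{a'})\,dt\,d\mu\,d\mu=2\int_M\oint_{c_a}\lambda\;d\mu(a)=2\pi\int_M\oint_{c_a}|w|^2d\vartheta\;d\mu(a).$$
Since $|w|^2=Kr^4/2$, the claim follows.
\end{proof}

The next lemma is a weighted Wirtinger inequality. Its proof is a Crofton formula, in the spirit of Busemann \cite{Bu76}.

\begin{lem}\label{lem overtaking}
Let $\beta\geqslant0$ and let $n$ be a smooth radial function on $\mathbb{C}$ with $0\leqslant n(Z)\leqslant1-\beta\min(|Z|^2,1)$. Put $N(\rho)\triangleq\int_0^\rho n(\sigma)\sigma\,d\sigma$. Let $Z:[0,\pi]\to\mathbb{C}$ be $C^1$ with $Z(0)=Z(\pi)$, and $\delta\triangleq\operatorname{Im}(e^{it}\dot Z)$. Then
$$\frac12\int_0^\pi\delta^2dt+\oint_ZN(|Z|)\,d\arg Z\geqslant\frac{\beta}{48}\int_0^\pi\min(|Z|^2,1)\,\delta^2dt.$$
\end{lem}
\begin{proof}
Write $U\triangleq e^{it}Z=v+i\xi$, so that $U(\pi)=-U(0)$ and $\delta=\dot\xi-v$. We first show that
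\begin{equation}\label{crofton}
\int_0^\pi\Phi\,dt+\oint_ZN\,d\arg Z\geqslant0,\qquad\Phi\triangleq\delta^2\int_0^1(1-\sigma)\,n(U+\sigma\delta)\,d\sigma.
\end{equation}
Only the values of $n$ on a bounded set are involved, so we may assume that $n$ has compact support.

\step{Counting the encounters} For each marker $z_0\in\mathbb{C}$, the function $\xi(t)-\operatorname{Im}(e^{it}z_0)$ takes opposite values at $0$ and $\pi$, so it vanishes somewhere. In other words, the map $(t,v')\mapsto e^{-it}(v'+i\xi(t))$ sends $[0,\pi]\times\mathbb{R}$ onto $\mathbb{C}$. Its Jacobian is $|\dot\xi-v'|$, and the area formula yields
\begin{equation}\label{count}
\int_0^\pi\mathcal{C}(\xi,\dot\xi)\,dt\geqslant\frac12\int_{\mathbb{C}}n=\pi N(\infty),\qquad\mathcal{C}(\xi,\kappa)\triangleq\frac12\int_{\mathbb{R}}|\kappa-v'|\,n(v'+i\xi)\,dv'.
\end{equation}
Since $n$ is radial,
$$\partial_\kappa^2\mathcal{C}=n(\kappa+i\xi),\qquad\partial_\kappa\mathcal{C}(\xi,v)=A\triangleq\int_0^vn(v'+i\xi)\,dv',\qquad\mathcal{C}(\xi,v)-vA=N(\infty)-N(|U|).$$
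Taylor's formula at $\kappa=v$ therefore reads
\begin{equation}\label{taylor}
\mathcal{C}(\xi,\dot\xi)=N(\infty)-N(|U|)+A\dot\xi+\Phi.
\end{equation}
The form $A\,d\xi-N\,d\arg U$ is closed and invariant under $U\mapsto-U$, so it has an even primitive. Hence
$$\int_0^\pi A\dot\xi\,dt=\int_UN\,d\arg U=\oint_ZN\,d\arg Z+\int_0^\pi N(|U|)\,dt.$$
Together with \eqref{count} and \eqref{taylor}, this proves \eqref{crofton}.

\step{The gain} Let $\mathtt{m}\triangleq\min(|U|,1)$. If the set of $\sigma>0$ with $|U+\sigma\delta|<\mathtt{m}/2$ is not empty, it is an interval $(\sigma_1,\sigma_2)$ with $\sigma_1|\delta|\geqslant\mathtt{m}/2$ and $(\sigma_2-\sigma_1)|\delta|\leqslant\mathtt{m}$. Thus $\sigma_2\leqslant3\sigma_1$, and the complement of this set in $[0,\frac12]$ has measure at least $\frac16$. Consequently
$$\tfrac12\delta^2-\Phi=\delta^2\int_0^1(1-\sigma)\big(1-n(U+\sigma\delta)\big)d\sigma\geqslant\frac16\cdot\frac12\cdot\frac{\beta\mathtt{m}^2}{4}\,\delta^2.$$
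Adding the time integral of this inequality to \eqref{crofton} proves Lemma \ref{lem overtaking}.
\end{proof}

\subsection{Flow confinement and stretching argument}
\begin{prop}\label{prop virial}
Let $u$ be a classical solution of \eqref{euler} on $[0,\pi]$ with $X(\pi,\cdot)=X_\star(\pi,\cdot)$. Assume that $C(t,\cdot)\triangleq X_\star(-t,X(t,\cdot))$ is untwisted. Then, for every $b\in\mathbb{R}$,
$$\int_MI_b(c_a)\,d\mu(a)\leqslant0.$$
\end{prop}
\begin{proof}
The labels whose trajectory meets $0$ form the $C^1$ curve $t\mapsto X(t,\cdot)^{-1}(0)$. So almost every $c_a$ is a $C^1$ loop in $M\setminus\{0\}$. Consider
$$Y_t\triangleq X_\star(t)_*Y=Y+t(\partial_s\Omega)D.$$
By \eqref{chart} and (V3), the functions $Y_tx-x$ and $Y_ty-3y$ are smooth in $z$ and $O(r^5)$ near $0$. By Remark \ref{rem loss}, $Y_t$ is $C^1$ on $[0,\pi]\times M$. It points outward along $\partial M$ and satisfies
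$$\operatorname{div}Y_t=4,\qquad\partial_tY_t=[Y_t,u_\star],\qquad Y_\pi=X(\pi)_*Y.$$

\step{The endpoint terms} Put $W(a)\triangleq\int_0^\pi\big(\frac12|u|^2-P\big)\big(t,X(t,a)\big)dt$. Equation \eqref{euler} gives
$$\frac{d}{dt}X(t)^*g(u,\cdot)=d\Big[\big(\tfrac12|u|^2-P\big)\circ X(t)\Big].$$
Integrating in time, we get Weber's formula $X(\pi)^*g(u(\pi),\cdot)-g(u(0),\cdot)=dW$. Therefore
\begin{equation}\label{v1}
\Big[\int_Mg(u,Y_t)\,d\mu\Big]_0^\pi=\int_MdW(Y)\,d\mu=-4\int_0^\pi\!\!\int_M\big(\tfrac12|u|^2-P\big)+\int_{\partial M}W\,g(Y,\nu).
\end{equation}

\step{The boundary terms} Let $\tau$ be the arclength on $\partial M$ and $u_\tau$ the tangential velocity. There, \eqref{euler} gives $\partial_tu_\tau+\partial_\tau(\frac12|u|^2+P)=0$. So the form $u_\tau d\tau-(\frac12|u|^2+P)dt$ is closed on $[0,\pi]\times\partial M$. Its integral along $X(\cdot,a)$ is $W(a)$. By Lemma \ref{lem winding}, we may integrate it along $X_\star(\cdot,a)$ instead. Since $X_\star(t)$ carries the boundary measure $g(Y,\nu)d\tau$ to $g(Y_t,\nu)d\tau$, we find
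\begin{equation}\label{v2}
\int_{\partial M}W\,g(Y,\nu)=\int_0^\pi\!\!\int_{\partial M}\big(g(u,u_\star)-\tfrac12|u|^2-P\big)g(Y_t,\nu).
\end{equation}

\step{Elimination of the pressure} Testing \eqref{euler} against $Y_t$ gives
$$\frac{d}{dt}\int_Mg(u,Y_t)=\int_M\Big(g(u,\partial_tY_t)+\tfrac12(L_{Y_t}g)(u,u)+4P\Big)-\int_{\partial M}P\,g(Y_t,\nu).$$
Comparing with \eqref{v1} and \eqref{v2}, and setting $H_t\triangleq(L_{Y_t}+4)g$, we obtain
\begin{equation}\label{v3}
\int_0^\pi\!\!\int_M\Big(\tfrac12H_t(u,u)+g(u,\partial_tY_t)\Big)+\int_0^\pi\!\!\int_{\partial M}\big(\tfrac12|u|^2-g(u,u_\star)\big)g(Y_t,\nu)=0.
\end{equation}
Let $e\triangleq u-u_\star$ and $\alpha\triangleq g(u_\star,\cdot)$. Since $L_{Y_t}\alpha=(L_{Y_t}g)(u_\star,\cdot)+g(\partial_tY_t,\cdot)$, we have
$$\tfrac12H_t(u,u)+g(u,\partial_tY_t)=\tfrac12H_t(e,e)+\big((L_{Y_t}+4)\alpha\big)(e)+\tfrac12\operatorname{div}\big(|u_\star|^2Y_t\big).$$
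The divergence theorem applies to the last term, because $|u_\star|^2$, $Y_t$ and the density of $\mu$ are smooth in $z$. Thus \eqref{v3} becomes
\begin{equation}\label{v4}
\int_0^\pi\!\!\int_M\Big(\tfrac12H_t(e,e)+\big((L_{Y_t}+4)\alpha\big)(e)\Big)=-\frac12\int_0^\pi\!\!\int_{\partial M}|e|^2g(Y_t,\nu)\leqslant0.
\end{equation}

\step{Passing to relative trajectories} At the point $X(t,a)$ we have $e=dX_\star(t)\dot c_a$. By (V3), $X_\star(t)^*\alpha=\Gamma d\vartheta+dS_t$, where $S_t\triangleq S\circ X_\star(t)+t\int\Gamma\,d\Omega$. Hence
$$X_\star(t)^*H_t=6h_t,\qquad X_\star(t)^*\big((L_{Y_t}+4)\alpha\big)=6\big(\gamma\,d\vartheta+d\cL S_t\big).$$
The function $\cL S_t$ and its time derivative are bounded, and
$$\int_0^\pi(d\cL S_t)(\dot c_a)\,dt=(\cL S_\pi-\cL S_0)(a)-\int_0^\pi(\partial_t\cL S_t)(c_a)\,dt.$$
This has zero integral in $a$, since $C(t,\cdot)$ preserves $\mu$. So \eqref{v4} is the claim for $b=0$. Finally, Remark \ref{rem loss} shows that $\dot c_a$ is $O(r^{-2})$ in the coordinate $z$. It is therefore $O(|w|^{-1/2})$ in the coordinate $w$, hence integrable, and Lemma \ref{lem winding} gives the claim for every $b$.
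\end{proof}

\begin{prop}\label{prop stretching}
If the vortex is stable, then no solution satisfies the assumptions of Proposition \ref{prop virial}.
\end{prop}
\begin{proof}
Otherwise $I_b(c_a)=0$ for almost every $a$, so $c_a$ is constant for almost every $a$ in $\{r<\varepsilon\}$. By continuity, $X=X_\star$ on $[0,\pi]\times\{r<\varepsilon\}$. Mark the two particles $z=0$ and $z=p$, with $p>0$ small. By \eqref{chart}, their initial distance in $M$ is $O(p^3)$. At time $\frac\pi2$ they are at $z=0$ and $z=ip+O(p^9)$, so their $x$-coordinates differ by $p+O(p^5)$. Letting $p\to0$, we see that $X(\frac\pi2,\cdot)$ is not Lipschitz, a contradiction.
\end{proof}

\section{Proof of the non-surjectivity}\label{sec proof}
It remains to find stable vortices for which $X_\star(\pi,\cdot)$ is regular. The first two subsections prove Theorem \ref{thm main}, with three parameters chosen in this order: $K$ large, then $b$ small, then $\varepsilon$ small. The last one proves Theorem \ref{thm flat}.

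\subsection{Construction of the vortex}
\subsubsection{The center}
The tensor $g_0\triangleq dq^2+\big(d(r^2p)\big)^2$ satisfies $d\big(g_0(D,\cdot)\big)=(1+3r^4)\,dp\wedge dq$. We look for a tensor with the same property which is smooth in a chart of type \eqref{chart}.

\begin{lem}\label{lem center}
Let $K>0$. Near $z=0$ there exist smooth functions $x,y,\sigma$ of $z$ and a symmetric tensor $g_\flat=dx^2+dy^2+O(r^\infty)$ with the following properties. The map $z\mapsto(x,y)$ is odd and injective, it satisfies \eqref{chart}, and
\begin{equation}\label{gflat}
g_\flat(D,\cdot)=g_0(D,\cdot)+d(p\sigma),\qquad\sigma=O(r^5),\qquad g_\flat(D,D)=\big(1+O(r^4)\big)p^2+\big(1+O(r^4)\big)K^2q^6.
\end{equation}
All the remainders are smooth in $z$.
\end{lem}
\begin{proof}
Write $\{f_1,f_2\}\triangleq\partial_qf_1\partial_pf_2-\partial_pf_1\partial_qf_2$, and consider the system
\begin{equation}\label{formal}
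\{x,y\}=Kr^2,\qquad\{x,Dx\}+\{y,Dy\}=1+3r^4.
\end{equation}

\step{Formal solution} We seek $x=q+x_5+x_9+\cdots$ and $y=y_3+y_7+\cdots$, where the index is the degree of homogeneity. We require $x$ to be odd in $q$ and even in $p$, and $y$ to be even in $q$ and odd in $p$. The first equation determines $\partial_py_{4j+3}$, hence $y_{4j+3}$, from the terms of lower degree. In particular $y_3=K(q^2p+\frac13p^3)$. For $j\geqslant1$, the part of degree $4j$ of the second equation reads
$$\partial_qx_{4j+1}+\partial_pDx_{4j+1}=R_j,$$
where $R_j$ is even in both variables and depends only on terms of lower degree.

Choose a homogeneous polynomial $H$, even in both variables, with $\partial_p^2H=R_j$. After adding a multiple of $q^{4j+2}$, it has zero mean on circles. Then $H=DF$ for a unique homogeneous polynomial $F$ with zero mean on circles, and $F$ is odd in both variables. Since $D\partial_p=\partial_pD-\partial_q$,
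$$\partial_q\partial_pF+\partial_pD\partial_pF=\partial_p^2DF=R_j.$$
So $x_{4j+1}\triangleq\partial_pF$ is a solution with the required parities.

\step{Smooth solution} By Borel's lemma, there is a smooth function $x$ with this Taylor series and these parities. In the local coordinates $(x,p)$, define $y\triangleq\int_0^pKr^2(\partial_qx)^{-1}dp'$, the integral being taken at fixed $x$. Then the first equation of \eqref{formal} holds exactly, so $y$ has the Taylor series found above. Moreover $y$ has the required parities and is strictly increasing in $p$ at fixed $x$, which gives the injectivity.

The left side of the second equation equals $1+3r^4+R$, where $R=O(r^\infty)$ is even in $p$. Set
$$\varrho\triangleq\int_0^pR(p',q)\,dp',\qquad g_\flat\triangleq dx^2+dy^2-\frac{\varrho}{p}\,dq^2.$$
The form $g_\flat(D,\cdot)=Dx\,dx+Dy\,dy-\varrho\,dq$ has differential $(1+3r^4)\,dp\wedge dq$. Hence $g_\flat(D,\cdot)-g_0(D,\cdot)$ is closed. It is $O(r^5)$ and changes sign under $p\mapsto-p$, so it has a primitive $p\sigma$ with $\sigma=O(r^5)$. Finally, $g_\flat(D,D)$ is even in $p$, it equals $p^2+O(r^6)$, and its value at $p=0$ is $K^2q^6+O(q^{10})$. This gives the last formula of \eqref{gflat}.
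\end{proof}

\subsubsection{The holes}
\begin{lem}\label{lem holes}
Let $m\geqslant2$ and $R_1>0$. There exist a smooth convex body with $m$ round holes $M$, containing $\{|w|\leqslant R_1\}$ in its interior, and a smooth vector field $Y$ on $M$, pointing outward along $\partial M$, such that
$$\operatorname{div}Y=4,\qquad\cL\big(|dw|^2\big)>0,\qquad Y=2w\quad\textnormal{near }\{|w|\leqslant R_1\}.$$
\end{lem}
\begin{proof}
By dilation, it is enough to find one $R_1>0$. We take $Y=2V$. The first two conditions then mean that $\operatorname{div}V=2$ and that the symmetric gradient of $V$ has eigenvalues larger than $-1$.

Let $f$ be smooth and $1$-periodic, with $f(w_1)=w_1$ near $0$ and $-\frac12\leqslant f'\leqslant1$. Put
$$V_0\triangleq\big(f(w_1),\,(2-f'(w_1))w_2\big).$$
Take a smooth convex body contained in $\{-\delta\leqslant w_1\leqslant m+\delta\}$ whose part above $[0,m]$ is $[0,m]\times[-\delta,\delta]$. For small $\delta$, the eigenvalues for $V_0$ exceed $-\frac34$ on this body. Near each integer $j$ we have $V_0=w-j$. So $V_0$ points strictly outward on the two ends, and it does so on the straight sides as well.

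Now remove the discs $\{|w-j|<\rho\}$ for $1\leqslant j\leqslant m$, and add to $V_0$ the divergence-free field
$$V_1\triangleq-\frac32\rho^2\sum_{j=1}^m\frac{w-j}{|w-j|^2}.$$
In a fixed neighborhood of $j$, the eigenvalues for $V_0+V_1$ are at least $-\frac12-O(\rho^2)$. Elsewhere they change by $O(\rho^2)$. On $|w-j|=\rho$ we have $V_0+V_1=-\frac12(w-j)+O(\rho^2)$, which points into the hole. Lastly, cutting off a local stream function of $V_1$ makes $V_1$ vanish near $0$, at a cost $O(\rho^2)$ in $C^1$. It suffices to take $\rho$ small.
\end{proof}
Note that the field $2w$ is $\partial_s$.

\subsubsection{The metric and the flow}
We fix the following smooth radial functions, independent of $K$, $b$ and $\varepsilon$.
\begin{itemize}
\item $B$ equals $r^3$ for $r\leqslant\frac12$ and $r$ for $r\geqslant2$, with $B\leqslant\partial_sB\leqslant3B$. Then $B\leqslant\min(r,r^3)$. We put $\widetilde B\triangleq(\cL B^2)^{1/2}$, which equals $\sqrt{5/3}\,r^3$ for $r\leqslant\frac12$ and $r$ for $r\geqslant2$.
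\item $\eta_+\triangleq\cos\theta_+$, where $\theta_+$ is nondecreasing, vanishes exactly for $r\leqslant3$, and equals $\frac\pi2$ for $r\geqslant4$.
\item $\eta_-$ is supported in $[5,7]$, with $\eta_-^2\leqslant\frac12$ and $\int_0^\infty r^5\eta_-^2\,dr=\int_0^\infty r^5\eta_+^2\,dr$. This is possible since $\frac12(7^6-5^6)>4^6$.
\end{itemize}
The flow is $u_\star\triangleq\Omega D$, where
\begin{equation}\label{Omega}
\widetilde\Omega\triangleq\eta_+^2-\eta_-^2,\qquad\Omega(r)\triangleq\frac{6}{r^6}\int_0^r\rho^5\,\widetilde\Omega(\rho)\,d\rho,\qquad\textnormal{so that}\qquad\Omega+\tfrac16\partial_s\Omega=\widetilde\Omega.
\end{equation}
We have $\Omega=1$ for $r\leqslant3$ and $\Omega=0$ for $r\geqslant7$.

Let $K\geqslant4$. Choose $\chi_0$ equal to $1$ near $0$ and to $0$ near $[1,\infty)$, with $-K^{-2}\leqslant\partial_s\chi_0\leqslant0$, and put $\chi\triangleq\chi_0(r/\varepsilon)$. We extend $g_0$ by the formula $g_0=dq^2+\big(d(B\cos\vartheta)\big)^2$. On $\{0<r\leqslant8\}$ we define
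\begin{equation}\label{metric}
g_1\triangleq\chi g_\flat+(1-\chi)g_0+2\sigma\,dq\,d\chi,\qquad\Lambda\triangleq g_1(D,D),\qquad g\triangleq g_1+\frac{K^2r^4-\det g_1}{\Lambda}\,(r\,dr)^2.
\end{equation}
Determinants are computed in the coordinates $(p,q)$. For $2\leqslant r\leqslant8$, this gives $g=r^2d\vartheta^2+K^2r^6ds^2$. For $r\geqslant8$ we put
$$g\triangleq R^2d\vartheta^2+K^2r^8R^{-2}ds^2,$$
where the smooth function $R$ satisfies $R\leqslant\partial_sR\leqslant3R$, equals $r$ near $8$, and equals $|w|$ for $r\geqslant r_1=r_1(K)$. Thus $g=|dw|^2$ for $r\geqslant r_1$. We take $M$ and $Y$ from Lemma \ref{lem holes}, with $\{|w|\leqslant R_1\}=\{r\leqslant r_1\}$. They depend only on $K$ and $m$. The bounds on $\partial_sR$ and Lemma \ref{lem holes} give
\begin{equation}\label{outer}
\cL g>0\qquad\textnormal{on }M\cap\{r\geqslant8\}.
\end{equation}

We also need expansions in $\{0<r\leqslant\varepsilon\}$. Write $O_j$ for any function $f$ with $|f|+|\partial_sf|\leqslant C_Kr^j$, where $C_K$ does not depend on $\varepsilon$. Let $\mathtt{t}\triangleq K^2r^4-(r^2+2p^2)^2$, so that $0\leqslant\mathtt{t}\leqslant(K^2-1)r^4$. Lemma \ref{lem center} and the identity $g_0(D,D)=p^2+r^4q^2$ give
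\begin{align}
g_1&=(1+O_4)\,dq^2+O_4\,dq\,dp+\big(K^2r^4-(1-\chi)\mathtt{t}+O_8\big)dp^2,\label{g1}\\
\Lambda&=(1+O_4)\,p^2+(1+O_4)\big(1+(K^2-1)\chi\big)q^6.\nonumber
\end{align}
Since $-1\leqslant\partial_s\log\big(1+(K^2-1)\chi\big)\leqslant0$, it follows that, for small $\varepsilon$ and some $c_0>0$,
\begin{equation}\label{Lambda}
\Lambda\geqslant c_0(p^2+r^6),\qquad0\leqslant\partial_s\Lambda\leqslant7\Lambda,\qquad K^2r^4-\det g_1=(1-\chi)\mathtt{t}+O_8.
\end{equation}

\begin{lem}\label{lem is vortex}
For small $\varepsilon$, $(M,g,Y,u_\star)$ is a singular vortex, and $\gamma=\frac12(r^2+\widetilde B^2)\,\widetilde\Omega$.
\end{lem}
\begin{proof}
Adding $\kappa(r\,dr)^2$ to $g_1$ increases its determinant by $\kappa\Lambda$. So $\det g=K^2r^4$ and $g(D,D)=\Lambda>0$. Hence $g$ is a metric away from $0$, with the required area measure. Near $0$ we have $g_1=g_\flat$ and $K^2r^4-\det g_\flat=O(r^\infty)$. With \eqref{Lambda}, this gives $g=dx^2+dy^2+O(r^\infty)$. By Remark \ref{rem loss}, $g$ is a smooth metric at $0$. This proves (V1), and (V2) holds with $r_0=8$.

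Next, \eqref{gflat} and \eqref{metric} give, for $r\leqslant8$,
$$g(D,\cdot)=g_0(D,\cdot)+d(\chi p\sigma)=\tfrac12(r^2+B^2)\,d\vartheta+dS,\qquad S\triangleq\tfrac12(r^2-B^2)\sin\vartheta\cos\vartheta+\chi p\sigma.$$
The function $S$ vanishes for $r\geqslant2$, so (V3) holds with $\Gamma=\frac12(r^2+B^2)\Omega$. The formula for $\gamma$ follows from the definition of $\widetilde B$ when $r\leqslant3$, and from \eqref{Omega} when $r\geqslant2$.
\end{proof}

\subsection{Stability of the vortex}
Fix a smooth function $\theta_0$, equal to $0$ on $[0,1]$ and to $\frac\pi2$ on $[2,\infty)$, and put $\zeta\triangleq\sin\theta_0(r/\varepsilon)$. We shall apply Lemma \ref{lem overtaking} to the images of a loop under the four maps $Z_j:M\to\mathbb{C}$,
$$Z_1\triangleq r\eta_+e^{i\vartheta},\qquad Z_2\triangleq i\zeta\widetilde B\eta_+e^{i\vartheta},\qquad Z_3\triangleq r\eta_-e^{-i\vartheta},\qquad Z_4\triangleq iZ_3.$$
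The part of $h_t$ which is then left over is
$$\ell_t\triangleq h_t-\sum_{j=1}^4\delta_j^2,\qquad\delta_j\triangleq\operatorname{Im}(e^{it}dZ_j).$$

\begin{lem}\label{lem leftover}
There exist $K$ and $C_K$ such that, for all small $\varepsilon$ and all $t\in[0,\pi]$:
\begin{enumerate}[label=(\roman*)]
\item $\ell_t\geqslant r^4|dz|^2-C_Kr^4\delta_1^2$ for $0<r\leqslant\varepsilon$;
\item $\ell_t\geqslant0$ for $\varepsilon\leqslant r\leqslant3$;
\item on $M\cap\{r>3\}$, the form $\ell_t$ is positive definite and independent of $\varepsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
For $r\leqslant3$, the form $\ell_t$ is the pull-back of $\ell_0$ by the rotation of angle $t$. So in $(i)$ and $(ii)$ we may take $t=0$, and then $h_0=\cL g$ and $\delta_1=dq$. Below, $C$ denotes constants independent of $K$ and $\varepsilon$.

$(i)$ Here $Z_2=Z_3=Z_4=0$. We have
$$(\partial_s+6)\big(K^2r^4-(1-\chi)\mathtt{t}\big)=10\big(K^2r^4-(1-\chi)\mathtt{t}\big)+\mathtt{t}\,\partial_s\chi\geqslant9r^4.$$
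By \eqref{g1} and Young's inequality,
$$6\cL g_1\geqslant(6-C_Kr^4)\,dq^2+(8r^4-C_Kr^8)\,dp^2.$$
For the last term of \eqref{metric}, note that $6\cL\big(\kappa(r\,dr)^2\big)=(\partial_s\kappa+8\kappa)(r\,dr)^2$. By \eqref{Lambda},
$$(\partial_s+8)\frac{(1-\chi)\mathtt{t}}{\Lambda}=\frac{\mathtt{t}}{\Lambda}\Big(-\partial_s\chi+(1-\chi)\Big(12-\frac{\partial_s\Lambda}{\Lambda}\Big)\Big)\geqslant0.$$
The contribution of $O_8/\Lambda$ is bounded in absolute value by
$$\frac{C_Kr^8}{p^2+r^6}\,(q^2dq^2+p^2dp^2)\leqslant C_K(r^4dq^2+r^8dp^2).$$
Thus $\cL g\geqslant(1-C_Kr^4)\,dq^2+r^4dp^2$ for small $\varepsilon$, which gives $(i)$.

$(ii)$ Here $g_1=g_0$ and $\Lambda=r^2\cos^2\vartheta+B^2\sin^2\vartheta$, so $\Lambda\leqslant r^2$ and $\partial_s\Lambda\leqslant6\Lambda$. Moreover,
$$g=g_0+\frac{(K^2-\Delta^2)r^8}{\Lambda}\,ds^2,\qquad\Delta\triangleq r^{-3}\big(B\sin^2\vartheta+\partial_sB\cos^2\vartheta\big)\in(0,3],$$
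and $\partial_s\Delta$ is bounded. Hence $\cL(g-g_0)\geqslant(K^2-C)r^6ds^2$ for large $K$. Next, $\cL(dq^2)=dq^2$ and
$$\big(d(B\cos\vartheta)\big)^2=B^2\sin^2\vartheta\,d\vartheta^2-\partial_s(B^2)\sin\vartheta\cos\vartheta\,d\vartheta\,ds+(\partial_sB)^2\cos^2\vartheta\,ds^2.$$
The first two coefficients are linear in $B^2$, so
$$\cL\Big(\big(d(B\cos\vartheta)\big)^2\Big)\geqslant\big(d(\widetilde B\cos\vartheta)\big)^2-Cr^6ds^2.$$
Finally, the Cauchy--Schwarz inequality gives
$$\delta_2^2=\big(\sin\theta_0\,d(\widetilde B\cos\vartheta)+\cos\theta_0\,\widetilde B\cos\vartheta\,d\theta_0\big)^2\leqslant\big(d(\widetilde B\cos\vartheta)\big)^2+Cr^6ds^2,$$
where $\theta_0$ is evaluated at $r/\varepsilon$. Altogether $\ell_0\geqslant(K^2-C)r^6ds^2$.

$(iii)$ For $r\geqslant8$ we have $\ell_t=\cL g$, and \eqref{outer} applies. For $3<r\leqslant8$,
$$X_\star(t)^*g=r^2(d\vartheta+t\,\partial_s\Omega\,ds)^2+K^2r^6ds^2.$$
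Using \eqref{Omega} and $\eta_+^2+\eta_-^2=|\widetilde\Omega|$, we get
$$h_t\geqslant r^2(d\vartheta+t\,\partial_s\widetilde\Omega\,ds)^2+(K^2-C)r^6ds^2,\qquad\sum_{j=1}^4\delta_j^2=|dZ_1|^2+|dZ_3|^2\leqslant r^2|\widetilde\Omega|\,d\vartheta^2+C\,ds^2.$$
Put $\upsilon\triangleq\frac12(1-|\widetilde\Omega|)>0$. Then $(\partial_s\widetilde\Omega)^2\leqslant C\upsilon$. Indeed, $2\upsilon=\sin^2\theta_+$ for $r\leqslant5$, and $\upsilon\geqslant\frac14$ for $r\geqslant5$. By Young's inequality,
$$(d\vartheta+t\,\partial_s\widetilde\Omega\,ds)^2\geqslant(1-\upsilon)\,d\vartheta^2-C\,ds^2.$$
Hence $\ell_t\geqslant\upsilon r^2d\vartheta^2+(K^2-C)r^6ds^2$, and it remains to take $K$ large.
\end{proof}

From now on $K$ is fixed, and constants may depend on $K$ and $m$, but not on $b$ or $\varepsilon$.

\begin{prop}\label{prop stable}
If $b>0$ is small and $\varepsilon$ is small in terms of $b$, then the vortex is stable.
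\end{prop}
\begin{proof}
\step{Choice of the weight} Let $\rho(r)\triangleq r\eta_+(r)=|Z_1|$. Choose $3<r_2<r_3$ such that $0<\rho'\leqslant1$ on $[0,r_3]$. There is a smooth function $G$ on $[0,\infty)$ with
$$G\big(\rho(r)\big)=\tfrac14r^4\quad\textnormal{for }r\leqslant r_3,\qquad\min(\rho^3,\rho)\leqslant G'(\rho)\leqslant C\rho\quad\textnormal{for }\rho\geqslant0.$$
The function $Q\triangleq\frac12(1-\zeta^2)\widetilde B^2$ of the radius is supported in $[0,2\varepsilon]$, and $|Q'(\rho)|\leqslant C\varepsilon^2\rho^3$. Set
$$N(\rho)\triangleq\tfrac12\rho^2-bG(\rho)+Q(\rho),\qquad n(\rho)\triangleq N'(\rho)/\rho.$$
Then $n$ is a smooth radial function on $\mathbb{C}$. For $b$ small and $\varepsilon^2\ll b$, we have $0\leqslant n\leqslant1-\frac b2\min(\rho^2,1)$.

Let $c$ be a loop as in \eqref{def I}. We apply Lemma \ref{lem overtaking} to $Z_1\circ c$ with this weight, and to $Z_2\circ c$, $Z_3\circ c$, $Z_4\circ c$ with the weight $1$. Summing the four inequalities gives
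\begin{equation}\label{sum}
I_b(c)\geqslant\int_0^\pi\Big(\tfrac12\ell_t(\dot c,\dot c)+\tfrac{b}{96}\min(\rho^2,1)\,\delta_1(\dot c)^2\Big)dt+\oint_c\varpi,
\end{equation}
where, by Lemma \ref{lem is vortex},
$$\varpi\triangleq\Big(\gamma-\tfrac b4r^4-N(\rho)-\tfrac12|Z_2|^2+r^2\eta_-^2\Big)d\vartheta=\Big(b\big(G(\rho)-\tfrac14r^4\big)+Q(r)-Q(\rho)\Big)d\vartheta.$$

\step{The remainder} The form $\varpi=\varpi_1dw_1+\varpi_2dw_2$ vanishes for $r\leqslant r_3$, and its $C^1$ norm is at most $C(b+\varepsilon)$. Take a smooth function $\psi$, equal to $1$ for $r\geqslant r_3$ and to $0$ for $r\leqslant r_2$. Since $c$ is closed,
$$\oint_c\varpi=\sum_{j=1}^2\oint_c\big(\varpi_j-\varpi_j(c(0))\big)\,d(\psi w_j).$$
Both factors vary only while $r(c)\geqslant r_2$. Therefore, by Lemma \ref{lem leftover}-$(iii)$ and compactness,
$$\Big|\oint_c\varpi\Big|\leqslant C(b+\varepsilon)\Big(\int_{\{r(c)\geqslant r_2\}}|\dot c|\,dt\Big)^2\leqslant C(b+\varepsilon)\int_{\{r(c)\geqslant r_2\}}\ell_t(\dot c,\dot c)\,dt.$$
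For $b$ and $\varepsilon$ small, this is absorbed by the first term of \eqref{sum}.

\step{The center} For $r\leqslant\varepsilon$ we have $\rho=r$, and $\frac12C_Kr^4\leqslant\frac{b}{96}r^2$ once $\varepsilon^2\ll b$. Lemma \ref{lem leftover} then turns \eqref{sum} into
$$I_b(c)\geqslant\frac12\int_{\{r(c)\leqslant\varepsilon\}}r^4|dz(\dot c)|^2dt.$$
The right side is positive when $c$ is nonconstant and starts in $\{r<\varepsilon\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Take the vortex of Proposition \ref{prop stable}. The surface $M$ is homeomorphic, hence diffeomorphic, to a disc with $m$ holes. Let $\varphi\triangleq X_\star(\pi,\cdot)$. For $r\leqslant3$ it is the map $z\mapsto-z$, which reads $(x,y)\mapsto(-x,-y)$ near $0$ by Lemma \ref{lem center}. So $\varphi$ is a smooth area-preserving diffeomorphism. It is the identity for $r\geqslant7$, and $g$ is Euclidean for $r\geqslant r_1$, which is $(i)$. By the theorems of Smale \cite{Sm59} and Moser \cite{M65}, the compactly supported area-preserving diffeomorphisms of an open disc form a connected group, which gives $(ii)$.

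Suppose that a classical solution reaches $\varphi$. After rescaling time, it does so at $T=\pi$. By Lemma \ref{lem winding}-$(i)$, the isotopy $X_\star(-t,X(t,\cdot))$ is untwisted. This contradicts Proposition \ref{prop stretching} and proves $(iii)$. For $s>2$, solutions of class $H^s$ are classical, whence the last assertion.
\end{proof}

\subsection{The Euclidean case}
\begin{proof}[Proof of Theorem \ref{thm flat}]
\step{An exact steady flow} Let $\Pi(x)=\frac12x^2+O(x^6)$ be an even polynomial. The Cauchy--Kovalevskaya theorem provides analytic functions $E,y,f$ of $(x,v)$ near the origin, such that
$$\partial_vE=vJ,\qquad\partial_vy=EJ,\qquad\partial_vf=\partial_xy,\qquad J\triangleq\frac{1+(\partial_xy)^2}{1+E\,\partial_xf},\qquad(E,y,f)|_{v=0}=(\Pi,0,-\Pi\Pi').$$
By uniqueness, $E$ is even and $y,f$ are odd under $(x,v)\mapsto(-x,-v)$. Writing $\varrho^2\triangleq x^2+v^2$, we have
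\begin{equation}\label{CK}
J=1+O(\varrho^4),\qquad E=\tfrac12\varrho^2+O(\varrho^6),\qquad y=\tfrac12\big(x^2v+\tfrac13v^3\big)+O(\varrho^7).
\end{equation}
Since $\partial_vy>0$ away from the origin, the map $(x,v)\mapsto(x,y)$ is injective. We take $g\triangleq dx^2+dy^2$ and
$$u_\star\triangleq v\,\partial_x-J^{-1}\partial_xE\,\partial_v.$$
This field preserves $E$ and $J\,dv\wedge dx$, hence also $dy\wedge dx=EJ\,dv\wedge dx$. We have $u_\star y=v\,\partial_xy-E\,\partial_xE=f$, because the last two expressions agree at $v=0$ and have the same $v$-derivative. Therefore
\begin{equation}\label{curl}
d\big(g(u_\star,\cdot)\big)=d(v\,dx+f\,dy)=\big(1+(\partial_xy)^2-EJ\,\partial_xf\big)dv\wedge dx=J\,dv\wedge dx.
\end{equation}

\step{Tuning the period} The orbit $\{E=e\}$ has period $T(e)=\frac{d}{de}\int_{\{E<e\}}J\,dx\,dv$. By the Morse lemma $T$ is smooth up to $e=0$, and $T(e)=2\pi+O(e^2)$.

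Let us add $\kappa x^{2j}$ to $\Pi$, with $j\geqslant3$. Denote by $d$ the order of vanishing of the resulting change in $J$, and put $d'\triangleq\min(2j,d+2)$. By the equations, the changes in $E,y,f$ have orders at least $d'$, $d'+1$, $d'+1$. The formula for $J$ then gives $d\geqslant d'+2$, so $d\geqslant2j+2$. Hence $E$ changes by $\kappa x^{2j}+O(\varrho^{2j+4})$, and $T$ changes by
$$-\kappa\,j\,2^je^{j-1}\int_0^{2\pi}\sin^{2j}\vartheta\,d\vartheta+O(e^j).$$
By induction on $j$, we can choose $\Pi$ so that $T(e)=2\pi+O(e^L)$, with $L\triangleq2k+4$.

\step{The coordinate $z$} The field $\frac{T(E)}{2\pi}u_\star=v\partial_x-x\partial_v+O(\varrho^5)$ generates a smooth circle action $(\mathcal{I}_t)$, which commutes with $(x,v)\mapsto(-x,-v)$. The function
$$z_0\triangleq\frac1{2\pi}\int_0^{2\pi}e^{-it}\,(v+ix)\circ\mathcal{I}_t\,dt=v+ix+O(\varrho^5)$$
is an odd local coordinate with $z_0\circ\mathcal{I}_t=e^{it}z_0$. In this coordinate, $dy\wedge dx$ has a smooth radial density $\frac12|z_0|^2(1+O(|z_0|^4))$. A smooth radial rescaling $z=z_0(1+O(|z_0|^4))$ makes this density equal to $\frac12r^2$. By \eqref{CK}, the relations \eqref{chart} hold with $K=\frac12$. Moreover $u_\star=\Omega D$, with $\Omega=2\pi/T=1+O(r^{2L})$. The form \eqref{curl} is invariant under rotations of $z$, so (V3) holds with $\Gamma=\frac12r^2+O(r^6)$. Taking $M\triangleq\{r\leqslant\varepsilon\}$ and $Y\triangleq\partial_s$, we obtain a singular vortex. The chart $(x,y)$ identifies $M$ with a Euclidean domain, whose boundary is an analytic level curve of $E$.

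\step{Conclusion} We have $X_\star(t,z)=e^{it}z+O(r^{2L+1})$. Let $\delta_1\triangleq\operatorname{Im}(e^{it}dz)$. By \eqref{chart},
$$g=\big(1+O(r^4)\big)dq^2+O(r^4)\,dq\,dp+\big(\tfrac14r^4+O(r^8)\big)dp^2,$$
so that $h_t\geqslant(1-Cr^4)\,\delta_1^2+\frac14r^4|dz|^2$ for small $\varepsilon$. The function $N\triangleq\gamma-\frac14r^4$ satisfies $N'/r=1-r^2+O(r^4)$. Thus $N'/r$ extends from $M$ to a weight as in Lemma \ref{lem overtaking}, with $\beta=\frac12$. That lemma gives $I_1(c)\geqslant\frac18\int_0^\pi r^4|dz(\dot c)|^2dt$ for small $\varepsilon$, so the vortex is stable.

The map $\varphi\triangleq X_\star(\pi,\cdot)$ differs from $(-x,-y)$ by a smooth function of $z$ which is $O(r^{2L+1})$. By Remark \ref{rem loss} it is of class $C^k$. Being an area-preserving homeomorphism, it is a $C^k$ diffeomorphism. If a classical flow $X$ were homotopic to $X_\star$ with fixed endpoints, then $X_\star(-t,X(t,\cdot))$ would be untwisted. Proposition \ref{prop stretching} excludes this.
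\end{proof}

\begin{remark}
The derivation of \eqref{v3} also applies with $u_\star=0$ to the Euclidean domains of Lemma \ref{lem holes}. It shows that a classical solution with $X(\pi,\cdot)=\mathrm{id}$ vanishes. These domains therefore carry no nonconstant closed geodesic, which answers for them another question raised in \cite[Sec. 5.3]{KMS23}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AS26} T. Alazard, A. R. Said, \textit{Generic small-scale creation in the two-dimensional Euler equation,} arXiv:2603.13079.
\bibitem{A66} V. I. Arnold, \textit{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits,} Annales de l'Institut Fourier 16 (1966), 319--361.
\bibitem{B89} Y. Brenier, \textit{The least action principle and the related concept of generalized flows for incompressible perfect fluids,} Journal of the American Mathematical Society 2 (1989), 225--255.
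\bibitem{Bu76} H. Busemann, \textit{Problem IV: Desarguesian spaces,} Proceedings of Symposia in Pure Mathematics 28 (1976), 131--141.
\bibitem{DE23} T. D. Drivas, T. M. Elgindi, \textit{Singularity formation in the incompressible Euler equation in finite and infinite time,} EMS Surveys in Mathematical Sciences 10 (2023), arXiv:2203.17221.
\bibitem{DEJ24} T. D. Drivas, T. M. Elgindi, I.-J. Jeong, \textit{Twisting in Hamiltonian flows and perfect fluids,} Inventiones Mathematicae 238 (2024), arXiv:2305.09582.
\bibitem{DHM26} T. D. Drivas, P. Heslin, G. Misio{\l}ek, \textit{Distance geometry and a hydrodynamical Hopf--Rinow criterion,} arXiv:2610.03926.
\bibitem{EM70} D. G. Ebin, J. Marsden, \textit{Groups of diffeomorphisms and the motion of an incompressible fluid,} Annals of Mathematics 92 (1970), 102--163.
\bibitem{EMP06} D. G. Ebin, G. Misio{\l}ek, S. C. Preston, \textit{Singularities of the exponential map on the volume-preserving diffeomorphism group,} Geometric and Functional Analysis 16 (2006), 850--868.
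\bibitem{ER91} Y. Eliashberg, T. Ratiu, \textit{The diameter of the symplectomorphism group is infinite,} Inventiones Mathematicae 103 (1991), 327--340.
\bibitem{GG97} J.-M. Gambaudo, \'E. Ghys, \textit{Enlacements asymptotiques,} Topology 36 (1997), 1355--1379.
\bibitem{H21} P. Heslin, \textit{Two-point boundary value problems on diffeomorphism groups,} arXiv:2110.12278.
\bibitem{KMS23} B. Khesin, G. Misio{\l}ek, A. Shnirelman, \textit{Geometric hydrodynamics in open problems,} Archive for Rational Mechanics and Analysis 247 (2023), arXiv:2205.01143.
\bibitem{KS84} R. J. Knops, C. A. Stuart, \textit{Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity,} Archive for Rational Mechanics and Analysis 86 (1984), 233--249.
\bibitem{MR25} G. M. Marin, E. Roulley, \textit{Filamentation near monotone zonal vortex caps,} arXiv:2505.12197.
\bibitem{MP10} G. Misio{\l}ek, S. C. Preston, \textit{Fredholm properties of Riemannian exponential maps on diffeomorphism groups,} Inventiones Mathematicae 179 (2010), 191--227.
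\bibitem{M65} J. Moser, \textit{On the volume elements on a manifold,} Transactions of the American Mathematical Society 120 (1965), 286--294.
\bibitem{P72} E. N. Parker, \textit{Topological dissipation and the small-scale fields in turbulent gases,} The Astrophysical Journal 174 (1972), 499--510.
\bibitem{S85} A. Shnirelman, \textit{On the geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid,} Mathematics of the USSR-Sbornik 56 (1987), 79--105.
\bibitem{S00} A. Shnirelman, \textit{On the $L^2$-stability and $L^2$ controllability of steady flows of an ideal incompressible fluid,} arXiv:math/0003233.
\bibitem{S05} A. Shnirelman, \textit{Microglobal analysis of the Euler equations,} Journal of Mathematical Fluid Mechanics 7 (2005), S387--S396.
\bibitem{Sm59} S. Smale, \textit{Diffeomorphisms of the 2-sphere,} Proceedings of the American Mathematical Society 10 (1959), 621--626.
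\bibitem{vB85} A. A. van Ballegooijen, \textit{Electric currents in the solar corona and the existence of magnetostatic equilibrium,} The Astrophysical Journal 298 (1985), 421--430.
\bibitem{ZHQB18} Y. Zhou, Y.-M. Huang, H. Qin, A. Bhattacharjee, \textit{Constructing current singularity in a 3D line-tied plasma,} The Astrophysical Journal 852 (2018), 3.
\end{thebibliography}
\end{document}
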